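\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\w}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\bd}{O(|\partial\Lambda|)}

\title{\bf Percolation Threshold and First-Order Transition for the Multi-type Widom--Rowlinson Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\centerline{\textbf{Abstract}}
In the continuum Widom--Rowlinson model, balls carry one of $q$ types and may overlap only when their types agree. For every dimension $d\ge2$ and all large $q$, we prove that this model has a percolation threshold $z_c$, although no monotonicity in the activity is known. We also prove that the transition is of first order. At $z_c$, which is of order $\log q$, the density jumps and $q$ percolating phases coexist with a non-percolating one. The proof needs no description of the latter phase, which is comparable to a system of hard spheres near close packing.

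\vspace{5mm}
\noindent
KEY-WORDS: Gibbs point process, germ-grain model, Widom--Rowlinson model, percolation threshold, first-order phase transition, dead leaves model.

\section{Introduction}

A \emph{germ-grain model} is a union of compact sets placed at the points of a point process. It \emph{percolates} when this union has an unbounded connected component. In the Boolean model the germs are Poisson and raising the intensity only adds grains, so one critical value separates percolation from its absence \cite{MR}. Interactions usually destroy this argument. Coupier and Dereudre \cite{CD} proved that the planar Quermass model percolates at large activity, and deduced a phase transition for its multi-type version. They stressed that this does not give a threshold: percolation might disappear and return as the activity grows.

The difficulty is already present in the basic multi-type model, where the only interaction forbids grains of different types to meet. This is the \emph{Widom--Rowlinson model} \cite{WR}, the hard-core continuum analogue of the Potts model. It demixes at large activity \cite{Rue,CCK,GH}, and the proofs in \cite{CCK,GH} derive demixing from percolation. Two questions remain. Is there a single critical activity? And is the transition of first order when the number $q$ of types is large?

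With two types, monotonicity is available when one activity varies and the other is fixed, and Dereudre and Houdebert \cite{DH} proved sharpness in that direction. This does not give a threshold for equal activities. First-order transitions at large $q$ are known for the lattice Potts and Widom--Rowlinson models \cite{KS,GZ}. For continuum Potts models they are seen in simulations \cite{GLL} and proved for weak long-range potentials \cite{DMPV}. Other first-order transitions with finite range in the continuum have been obtained near a mean-field limit \cite{LMP,HJLP}, or between an almost empty and an almost saturated phase \cite{DR1,DR2}. To our knowledge, neither question had been answered for the symmetric Widom--Rowlinson model in any dimension $d\ge2$.\\

We answer both positively, for all $d\ge2$ and large $q$ (Theorems \ref{T1} and \ref{T2}). The obstacle is the mixed phase. Near the transition it is comparable to hard spheres at activity of order $q\log q$. No expansion is available there, and in most dimensions even the densest packings are unknown. We avoid describing this phase. An averaging argument shows that a droplet never gains more free energy than the pressure times the volume it excludes. The main step, the Surface Lemma, improves this inequality by a term proportional to the boundary of the droplet. A contour argument then shows that the two kinds of phase cannot mix.

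Several tools are borrowed. The averaging is an entropic version of an argument used for finite packings by Betke, Henk and Wills \cite{BHW}. We combine it with Shearer's inequality \cite{CGFS} and Matheron's dead leaves model \cite{Mat}. The decomposition of defects into islands comes from \cite{Gacs,DRS}.\\

Section \ref{S2} defines the model. Section \ref{S3} states the results and gives the elementary estimates for extreme activities. Section \ref{S4} contains the main proofs.

\section{Widom--Rowlinson Model}\label{S2}

\subsection{Notations}

The dimension $d\ge2$ is fixed, $q\ge2$ is an integer and $L=\log q$. We write $B(x,t)$ for a closed ball, $|A|$ for volume and $\#A$ for cardinality. The letters $c,C$ denote positive constants which may change from line to line; unless stated otherwise they depend only on $d$. The letter $\Lambda$ denotes a large cube. A term $\bd$ may depend on the parameters, but not on $\Lambda$ or on the configuration.

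Two sets are \emph{separated} if each point of one is at distance greater than $1$ from each point of the other. The \emph{halo} of a compact set $U$ is $U\oplus B(0,1)$.

A \emph{configuration} $\w$ is a locally finite subset of $\R^d$, and $\w_A=\w\cap A$. Its grains are the balls $B(x,\frac12)$, $x\in\w$. Join two points by an edge when their grains meet. The components of this graph are the \emph{clusters}, and $k(\w)$ is their number. A unit ball meets at most $C$ clusters. \emph{Percolation} means that some cluster is infinite.

We tile $\R^d$ by cubes of side $a=1/(2d)$, called \emph{cells}. Cells which touch are neighbours, and graph distance between cells is counted in \emph{steps}. Points in equal or neighbouring cells are joined by an edge, and a grain covers the cell of its germ. Cells are subdivided into \emph{pixels} of side $\delta$. Sets of cells are identified with their unions, and boundaries of cubes are ignored.

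\subsection{Interaction and pressure}

A \emph{typed} configuration assigns a type in $\{1,\dots,q\}$ to each point. It is \emph{admissible} if the type is constant on each cluster. For an activity $z>0$, let $\nu=\sum_n\frac{z^n}{n!}dx_1\cdots dx_n$, and let $\nu_q$ be the corresponding measure on typed configurations, with counting measure on the types. For a bounded Borel set $U$, the $\nu_q$-mass of the admissible configurations in $U$ is
$$
Z(U)=\int_{\w\subset U}q^{k(\w)}\,\nu(d\w).
$$
We write $Z(U;E)$ for the integral over an event $E$, and $P_\Lambda(E)=Z(\Lambda;E)/Z(\Lambda)$. Clearly
\begin{equation}\label{basic}
Z(U)\ge q(e^{z|U|}-1),\qquad Z(U\cup U')\le Z(U)Z(U'),
\end{equation}
and the second inequality is an equality for separated sets. The \emph{pressure} $p=p(z)=\lim|\Lambda|^{-1}\log Z(\Lambda)$ exists and satisfies $z\le p\le z+CL$. It is convex in $\log z$. Its left and right derivatives in $\log z$ are denoted by $\rho_-(z)$ and $\rho_+(z)$.

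\subsection{The Gibbs property}

A \emph{WR process} with activity $z$ is a stationary law $P$ on admissible configurations with the following property. Given the configuration outside a bounded Borel set, the configuration inside consists of $q$ independent Poisson processes of intensity $z$, conditioned on admissibility of the whole. Its total intensity is $\rho(P)$. We use four standard facts; see \cite{GH,Der} for the general theory.

\begin{itemize}
\item[(G1)] The intensity of type $i$ is $z$ times the probability that $B(0,1)$ contains no point of another type. This is the Georgii--Nguyen--Zessin formula.
\item[(G2)] If $U$ has diameter at most $1$, then given the outside, $\#\w_U$ is dominated by $1$ plus a Poisson variable of mean $z|U|$. Indeed, a non-empty $\w_U$ has one type, and given this type it is a Poisson process in a subset of $U$, conditioned to be non-empty. The same holds in finite volume, also when the activity varies from cell to cell.
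\item[(G3)] $P(\w_\Lambda\in E)\le e^{\bd}P_\Lambda(E)$. Indeed, given $\w_\Lambda$, the layer of width $1$ around $\Lambda$ is empty with probability at least $e^{-\bd}$, and given that it is empty, $\w_\Lambda$ has law $P_\Lambda$.
\item[(G4)] WR processes exist and are mixtures of ergodic WR processes. Their intensities fill the interval $[\rho_-(z),\rho_+(z)]$. They lie in it by (G3) and Jensen's inequality. The endpoints are attained by local limits as the activity tends to $z$ from either side; such limits exist by Poisson domination.
\end{itemize}

\section{Results}\label{S3}

\subsection{A percolation threshold exists}

\begin{theorem}\label{T1}
For every $d\ge2$ there is $q_0$ such that, for each $q\ge q_0$, there is $z_c\in(0,\infty)$ with the following properties.
\begin{itemize}
\item[(i)] If $z<z_c$, then under every WR process there is almost surely no percolation. The probability that $B(0,1)$ meets a cluster of diameter greater than $t$ decays faster than any power of $t$.
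\item[(ii)] If $z>z_c$, then under every WR process there is almost surely percolation.
\end{itemize}
\end{theorem}

Given the positions, finite clusters have independent uniform types. So all types have the same intensity below $z_c$. We do not claim uniqueness there, since the mixed phase may well crystallize. Our method gives no useful value of $q_0$, and says nothing about $q=2$.

\subsection{The phase transition is of first order}

\begin{theorem}\label{T2}
Let $d\ge2$ and $\eta>0$, and let $q$ be large enough.
\begin{itemize}
\item[(i)] For every $z\ge z_c$ there are ergodic WR processes $P_1,\dots,P_q$. Under $P_i$, the grains of an infinite cluster of type $i$ cover a fraction at least $1-\eta$ of space. Type $i$ has intensity at least $(1-\eta)z$, and each other type has intensity at most $\eta z$.
\item[(ii)] At $z=z_c$ there is also an ergodic WR process $P_0$ without percolation, and $\rho(P_0)<z_c/2$.
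\end{itemize}
In particular, at least $q+1$ phases coexist at $z_c$, and the pressure is not differentiable there.
\end{theorem}

The threshold can be located in terms of $v=|B(0,\frac12)|$ and the optimal sphere packing fraction $\Delta_d$.

\begin{proposition}\label{asym}
As $q\to\infty$, \ $\Delta_d-o(1)\le v z_c/\log q\le1+o(1)$.
\end{proposition}

\subsection{Small and large activities}

Fix $\ell\ge2$. A cluster, and each of its points, is \emph{long} if the cluster has diameter greater than $\ell$, and \emph{short} otherwise. A long point $x$ is \emph{thin} if the pixels meeting $\w\cap B(x,1)$ have total volume at most $L/(4z)$. Put $c_0=1/(4|B(0,2)|)$. For $z\le c_0L$, every long point is thin.

\begin{lemma}\label{easy}
There is $C_0=C_0(d)>c_0$ such that, for $q$ large in terms of $\delta$ and any $m$ cells of $\Lambda$:
\begin{itemize}
\item[(a)] the $P_\Lambda$-probability that each contains a thin point is at most $q^{-cm}$;
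\item[(b)] if $z\ge C_0L$, the $P_\Lambda$-probability that all are empty is at most $q^{-m}$.
\end{itemize}
Under a WR process, the same bounds hold for $m=1$, up to a factor $2$.
\end{lemma}

\begin{proof}
(a) Keep $m'\ge cm$ cells at mutual distances greater than $3$. Choose a thin point in each, and delete all other points within distance $1$ of the chosen ones. The chosen points become isolated, and each cluster involved keeps some further point. So $k$ increases by at least $m'$. The deleted points lie in a union of pixels of volume at most $m'L/(4z)$, which can be chosen in at most $C_\delta^{m'}$ ways. Integrating over the deleted points bounds the probability by $(C_\delta q^{-3/4})^{m'}$.

(b) Adding points to these cells lowers $k$ by at most $Cm$. The probability is therefore at most $(q^Ce^{-za^d})^m$.

Finally, suppose that any $m$ out of $M$ events occur together with probability at most $\eps^m$. The number $N$ of those which occur then satisfies $Ee^N\le e^{2\eps M}$. Our events are local, so (G3), Jensen's inequality and stationarity give the last assertion.
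\end{proof}

The real work concerns $z\in I:=[c_0L,C_0L]$. All estimates below are uniform on $I$.

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{S4}

\subsection{General scheme}

If a finite random configuration has density $f$ with respect to $\nu$, its entropy is $\Ent(\w)=-\int f\log f\,d\nu$. For typed configurations we use $\nu_q$. We will use the variational inequality
\begin{equation}\label{var}
\Ent(\w)+E\log F(\w)\le\log\int F\,d\nu\qquad(F\ge0).
\end{equation}
Under a WR process, choose a \emph{root} uniformly in each finite cluster, and let $\kappa$ be the intensity of the roots.

\begin{lemma}\label{bulk}
Let $A$ be a bounded Borel set, and let $U$ be compact with halo $V$. Then
$$
\log Z(A)\ge p|A|,\qquad \log Z(U)\le p|V|.
$$
For a WR process with intensity $\rho$, with types forgotten, $\Ent(\w_A)\ge(p-\kappa L)|A|$. Consequently
\begin{equation}\label{kappa}
p\le\kappa L+\rho\,(1+\log(z/\rho))\le\kappa L+z.
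\end{equation}
\end{lemma}

This is proved at the end of the present subsection. The next two lemmas are proved in Section \ref{Sgeo}. The first says that short clusters cannot fill much of space, however large $\ell$ is.

\begin{lemma}\label{short}
For each $\ell$ there is an integer $s\ge20$ with the following property. Let $Q$ be a cube of side $s$ made of cells. Call it typical if each of its cells contains at most $2za^d$ points, and the short clusters of $\w_Q$ contain at most $0.41z|Q|$ points. Put $X_Q=0$ if $Q$ is typical, and $X_Q=\#\w_Q/z$ otherwise. For each $\lambda>0$, the conditional mean of $e^{\lambda X_Q}$ given the outside tends to $1$ as $q\to\infty$, uniformly in the outside and in $z\in I$.
\end{lemma}

Put $r=4d$. A cell is \emph{wet} if every cell within $r$ steps of it contains a long point, \emph{dry} if none does, and \emph{bad} otherwise. Wet and dry cells are never neighbours. All points within $r$ steps of a wet cell belong to one cluster.

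We erase bad cells scale by scale. Let $g\ge100r$ be an integer and $b_j=g^{j^2}$. Let $\Gamma_0$ be the set of bad cells, and let $\sigma_0$ be the label, wet or dry, of the other cells. An \emph{island of level $j$} is a non-empty subset of $\Gamma_j$, of diameter at most $4b_j$ steps, lying more than $b_{j+1}/4$ steps from the rest of $\Gamma_j$. Its \emph{box} is the smallest rectangular box containing it, and its \emph{shell} consists of the cells one step from the box. Distinct islands of level $j$ are disjoint, hence far apart. A shell avoids $\Gamma_j$ and is connected, because $d\ge2$. So $\sigma_j$ is constant on it.

Remove all islands of level $j$ from $\Gamma_j$ to obtain $\Gamma_{j+1}$, and give each box the label of its shell to obtain $\sigma_{j+1}$. Neighbouring cells outside $\Gamma_{j+1}$ again have equal labels. Let $\HH_n$ be the union of the boxes of level less than $n$. Outside $\Gamma_n\cup\HH_n$ we have $\sigma_n=\sigma_0$.

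\begin{lemma}\label{islands}
Given $\eta>0$, the following holds for $g$ large enough and all $n$.
\begin{itemize}
\item[(a)] $\HH_n$ is more than $3r$ steps from $\Gamma_n$. A connected set of bad cells lies in $\Gamma_n$ or in one island of level less than $n$.
\item[(b)] Each box of level $j$ lies in a cube of radius at most $b_{j+1}/10$ steps, its court, which avoids $\Gamma_{j+1}$. The box fills at most a fraction $\eta2^{-j-1}$ of its court. Courts of the same level are disjoint.
\item[(c)] Two cells outside $\HH_n$ which are joined by a path of $\sigma_n$-wet cells are joined by a path of wet cells. A path with no dry cell and with diameter greater than $b_n$ steps has no $\sigma_n$-dry cell.
\item[(d)] There is $\tau_0=\tau_0(g)$ such that $\sum_\gamma e^{-\tau_0\#\gamma}\le2\exp(Me^{-2^n})$, where $\gamma$ runs over the possible values of $\Gamma_n$ contained in a given set of $M$ cells.
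\end{itemize}
\end{lemma}

The central estimate holds under any one of three hypotheses:
\begin{itemize}
\item[(H0)] $z\le c_0L$ or $z\ge C_0L$;
\item[(H1)] $z\in I$ and $\rho_-(z)\le z/2$;
\item[(H2)] $z\in I$, and some $z_1<z$ satisfies (H1), $\rho_+(z_1)\ge(1-\eta)z_1$ and $p(z_1)\le z_1+\eta a^{-d}L$.
\end{itemize}

\begin{lemma}[The Contour Lemma]\label{contour}
Choose $\ell$ large and $\delta$ small, then $s$ by Lemma \ref{short}, then any sufficiently small $\eta$, then $g$ by Lemma \ref{islands}. Let $\tau>0$ and let $q$ be large enough. Under (H0), (H1) or (H2), for all $n$ and all cubes $\Lambda$ tiled by cubes of side $s$,
$$
P_\Lambda(\Gamma_n=\gamma)\le\exp(\bd-\tau\#\gamma)\quad\text{uniformly in }\gamma.
$$
\end{lemma}

Let us deduce the theorems. Take $\tau=\tau_0+1$, assume one of the hypotheses, and let $P$ be an ergodic WR process. The event that a cell $x$ belongs to $\Gamma_n$ is local. By (G3) and Lemmas \ref{islands}(d) and \ref{contour},
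$$
E\,e^{\#\Gamma_n(\w_\Lambda)}\le\exp\big(\bd+a^{-d}|\Lambda|e^{-2^n}\big).
$$
Jensen's inequality and stationarity give $P(x\in\Gamma_n)\le e^{-2^n}$. The probability that $x$ lies in $\Gamma_n$ or in a box of level at least $n$ is thus at most
\begin{equation}\label{tail}
C\sum_{j\ge n}b_j^d\,e^{-2^j},
\end{equation}
which decays faster than any power of $b_{n+1}$. So $\sigma_n(x)$ is almost surely eventually constant, and its limit $\sigma_\infty$ does not depend on $x$. Lemma \ref{islands}(b) gives $P(x\in\HH_\infty)\le\eta$, where $\HH_\infty=\bigcup_n\HH_n$.

The edges of a long cluster meet no dry cell. By Lemma \ref{islands}(c), there is therefore no percolation if $\sigma_\infty$ is dry. If $\sigma_\infty$ is wet, all cells outside $\HH_\infty$ are wet and meet the same cluster. By ergodicity, exactly one of the following holds.
\begin{itemize}
\item \emph{$P$ is dry.} There is no percolation, and (\ref{tail}) bounds the tail of cluster diameters. Long points lie in $\HH_\infty$. If $z\in I$, Lemma \ref{short} gives $\rho(P)\le(0.41+2\eta+o(1))z<z/2$.
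\item \emph{$P$ is wet.} By (G1), it has the properties of some $P_i$ in Theorem \ref{T2}(i). Roots lie in $\HH_\infty$, so $\kappa\le\eta a^{-d}$, and $p\le z+\eta a^{-d}L$ by (\ref{kappa}).
\end{itemize}

For $z\le c_0L$, Lemma \ref{easy}(a) excludes wet processes. For $z\ge C_0L$, Lemma \ref{easy}(b) excludes dry ones, since a dry cell is within $C\ell$ steps of an empty cell. Define
$$
z_c=\inf\{z\ge c_0L:\ \rho_+(z)\ge z/2\}.
$$
By right-continuity, $\rho_+(z_c)\ge z_c/2$. By (G4), $c_0L<z_c\le C_0L$. Hypothesis (H1) holds on $[c_0L,z_c]$, and for $z\in[c_0L,z_c)$ every ergodic process is dry, since $\rho_+(z)<z/2$. At $z_c$, (G4) provides both a dry and a wet process.

Hence (H2) holds on $(z_c,C_0L]$ with $z_1=z_c$. It remains to exclude dry processes there, by showing that $\rho_-(z)\ge z/2$. For $z\le1.9z_c$, this follows from $\rho_-(z)\ge(1-\eta)z_c$. For larger $z$, note that $\rho_+(u)\le u+a^{-d}$ for all $u$, by (G2). So $p(u)-u\le C\eta L+C$ on $[z_c,C_0L]$, and convexity gives
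$$
\rho_-(z)\ge\frac{p(z)-p(z/1.9)}{\log1.9}\ge\frac{z-z/1.9-C\eta L-C}{\log 1.9}>\frac z2 .
$$
Ergodic decomposition now yields Theorem \ref{T1}. That theorem characterizes $z_c$, which therefore does not depend on $\eta$. Permuting the types yields Theorem \ref{T2}.\\

We end with the proof of Lemma \ref{bulk}. It uses a continuum form of Shearer's inequality.

\begin{lemma}\label{shearer}
Let $\w$ be a random configuration, typed or not, in a bounded Borel set $U$, with finite entropy. There is a signed measure $\mu$ on $U$ such that $\mu(U)=\Ent(\w)$, and $\mu(A)\le\Ent(\w_A)$ for all Borel $A\subset U$.
\end{lemma}

\begin{proof}
Identify $U$ with $[0,|U|)$ by a measure-preserving Borel bijection. Let $H(A)$ be the relative entropy of $\w_A$ with respect to the Poisson process. Then $\Ent(\w_A)=z|A|-H(A)$, with $qz$ in place of $z$ in the typed case. The function $H$ is increasing and supermodular. It is lower semicontinuous for convergence of sets in measure, since the laws of $\w_A$ completed by independent Poisson points outside $A$ then converge in total variation.

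Let $h$ be the Stieltjes measure of $t\mapsto H([0,t))$. If $A$ is a finite union of half-open intervals, adding them from left to right gives $H(A)\le h(A)$ by supermodularity. Lower semicontinuity extends this to Borel sets. Take $\mu(A)=z|A|-h(A)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{bulk}]
Apply Lemma \ref{shearer} to the normalized restriction of $\nu_q$ to admissible configurations in $U$. We obtain $\mu_U$, of total mass $\log Z(U)$, with $\mu_U(A)\le\log Z(A)$ for $A\subset U$. Then
$$
|A|\log Z(\Lambda)=\int\mu_\Lambda((A+y)\cap\Lambda)\,dy\le|\Lambda-A|\log Z(A),
$$
which gives the first inequality as $\Lambda$ grows.

For a WR process, (G3) gives $\Ent(\w_\Lambda)+L\,Ek(\w_\Lambda)\ge\log Z(\Lambda)-\bd$. Also $Ek(\w_\Lambda)\le\kappa|\Lambda|+\bd$. The same averaging, with stationarity, gives the bound on $\Ent(\w_A)$; each translate crossing $\partial\Lambda$ contributes at most $z|A|$. Taking $F=(\rho/z)^{\#\w}$ in (\ref{var}) gives (\ref{kappa}).

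For the upper bound, drop translates $V+y$ at the points $(y,t)$ of a unit Poisson process on $\R^d\times[0,T/|V|]$. From each $U+y$, keep the part not covered by earlier halos. Let $Y$ be the set left uncovered at the end. The kept parts and $Y$ are pairwise separated. A given point is uncovered at time $t$ with probability $e^{-t|V|}$. Using $\mu_U$, the part kept at time $t$ has mean $\log Z$ at least $e^{-t|V|}\log Z(U)$. Summing over the translates contained in $\Lambda$ by Mecke's formula, we obtain
\begin{equation}\label{leaves}
p\ge(1-e^{-T})\frac{\log Z(U)}{|V|}+\liminf_\Lambda\frac{E\log Z(Y\cap\Lambda)}{|\Lambda|}.
\end{equation}
The last term is nonnegative. Let $T\to\infty$.
\end{proof}

We record a consequence. If $Q$ is a cube of side $s\ge2$, then whatever the outside configuration,
\begin{equation}\label{cond}
P(\w_Q\in E\mid\text{outside})\le Z(Q;E)\,e^{-p(s-2)^d}.
\end{equation}

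\subsection{Proof of the Contour Lemma}

\subsubsection{Outline}

A bad cell is within $r$ steps of a long point, and also within $r$ steps of an empty cell. So Lemma \ref{easy} and a union bound over $C^{\#\gamma}$ choices settle (H0). From now on $z\in I$. By the same bound, we may discard the configurations in which at least half of the cells of $\gamma$ are within $r$ steps of a thin point.

We split each remaining configuration into a wet part and a droplet. The next lemma, proved in Section \ref{Ssurf}, shows that the boundary of the droplet is expensive. Define
$$
\partial_\alpha V=\{y\in V:\ |B(y,1/\alpha)\setminus V|>\alpha\}.
$$

\begin{lemma}[The Surface Lemma]\label{surface}
There are $c>0$ and $0<\alpha\le\min(\frac1{8C_0},\frac1{10\sqrt d})$, depending only on $d$, such that for large $q$, under (H1), every compact set $U$ with halo $V$ satisfies
$$
\log Z(U)\le p|V|-cL|\partial_\alpha V|.
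$$
\end{lemma}

The wet part needs no halo. For a finite set of cells $W$, let $\partial W$ be the set of its cells having a neighbour outside $W$. Call a point \emph{foreign} if its type is not $1$. Let $Z^{\rm wet}(W)$ be the $\nu_q$-mass of the admissible configurations in $W$ whose foreign points occupy at most $\eta\#W$ cells, none within $r$ steps of $W^c$.

\begin{lemma}\label{sea}
For $z\in I$, \ $\log Z^{\rm wet}(W)\le p|W|+C(1+\eta L)\#\partial W$.
\end{lemma}

\begin{proof}
The normalized measure on these configurations has entropy $\log Z^{\rm wet}(W)$. Let $\mu$ be given by Lemma \ref{shearer}. Give each lattice translate of $W$, called a leaf, an independent exponential arrival time and an independent sample of this measure. Each cell takes its content from the first leaf which covers it. Its position in that leaf is uniform. Hence the entropy of the resulting configuration in $\Lambda$, computed for fixed arrival times, has mean at least $\mu(W)|\Lambda|/|W|$.

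A \emph{seam cell} is a cell $x$ such that some $y$ within $r$ steps belongs to another leaf. This happens when the first leaf meeting $\{x,y\}$ covers only one of them, which has probability at most $C\#\partial W/\#W$. If it covers only $x$, then $x$ has no foreign point. If it covers only $y$, the position of $x$ in its own later leaf is still uniform, so $x$ has a foreign point with conditional probability at most $\eta$.

Let $N$ count the seam cells of $\Lambda$, and $N'$ those with a foreign point. Emptying the latter makes the configuration admissible. The content of each cell is admissible, and $Z(\text{cell})\le e^{CL}$. So the integral of $e^{-CLN'}$ over the possible configurations is at most $2^NZ(\Lambda)$. By (\ref{var}), the entropy is at most $\log Z(\Lambda)+N\log2+CL\,EN'$. Average over the arrival times and let $\Lambda$ grow.
\end{proof}

Passing from points to pixels causes a small overlap, bounded in Section \ref{Sgeo}.

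\begin{lemma}\label{overlap}
Let $U$ and $S$ be the unions of the pixels meeting two separated finite sets, and let $V$ be the halo of $U$. Then $S\cap V$ has volume at most $C\delta$ in each cell.
\end{lemma}

\subsubsection{When (H1) holds}

Let $\w\subset\Lambda$ be a remaining configuration with $\Gamma_n=\gamma$. Enlarge $\Lambda$ to a cube $\Lambda'$, tiled by the same grid of cubes of side $s$, which contains all cells within $b_n+3r$ steps of $\Lambda$ and has volume $|\Lambda|+\bd$. Define:
\begin{itemize}
\item $W$ and $D$, the sets of $\sigma_n$-wet and $\sigma_n$-dry cells of $\Lambda'$;
\item $S$, the union of the pixels of $\gamma$ containing a long point;
\item $U$, the union of $D$ and the pixels of $\gamma$ containing a short point;
\item $V$, the halo of $U$, and $G=\Lambda'\setminus(V\cup S\cup W)$.
\end{itemize}
Call these sets the \emph{sketch} of $\w$. Given $\gamma$, there are at most $C_\delta^{\#\gamma}$ sketches. The sets $U,S,W$ are disjoint and cover $\w$. By Lemma \ref{islands}(a), the cells of $W$ and $D$ within $3r$ steps of $\gamma$ are truly wet and truly dry. By Lemma \ref{islands}(b), $\HH_n$ fills at most a fraction $\eta$ of each of $W$ and $D$, since $\sigma_n$ is constant on each court. We need three observations.

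\emph{Volumes.} A wet cell has no short point and no dry cell within $r$ steps, so $V\cap W=\emptyset$. Likewise $S$ is separated from $D$. Lemma \ref{overlap} gives
\begin{equation}\label{vol}
|V|+|S|+|W|+|G|\le|\Lambda|+C\delta\#\gamma+\bd.
\end{equation}

\emph{Boundary.} Take a cell of $\gamma$ with no thin point within $r$ steps. Within $r$ steps of it there are a long point $\xi$ and a cell $y$ without long points. The pixels meeting $\w\cap B(\xi,1)$ lie in $S\cup W$ and have volume greater than $1/(4C_0)$. For small $\delta$ it follows that $|B(\xi,2)\setminus V|>\alpha$. The cell $y$ avoids $S\cup W$. So either $y\subset G$, or $y$ meets a unit ball contained in $V$. Since $1/\alpha\ge10\sqrt d$, such a ball lies in $\partial_\alpha V$. This applies to at least half of the cells of $\gamma$, so
\begin{equation}\label{gain}
|G|+|\partial_\alpha V|\ge c\#\gamma .
\end{equation}

\emph{Long clusters.} At most $C\#\gamma/\ell$ long clusters have a point within one step of $\gamma$. To see this, let $J$ be the set of cells met by the edges of such a cluster. Consider the neighbours of $J$ which can be joined to infinity outside $J$ through cells sharing faces. This outer boundary is connected, as for any finite connected set of cells \cite{Tim}. Its cells are bad, since they are within $r$ steps of the cluster but do not meet it. It cannot lie in an island of level less than $n$, because the box of that island would contain $J$ and be close to $\gamma$. So it lies in $\gamma$. It has at least $c\ell$ cells, and each cell serves at most $C$ clusters, which proves the claim.

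Consequently
$$
k(\w)\le k(\w_U)+C\#\gamma/\ell+k'(\w_W),
$$
where $k'$ counts the clusters of $\w_W$ which avoid $\partial W$. Now $q^{k'}$ is the number of admissible typings of $\w_W$ with type $1$ in $\partial W$. By Lemma \ref{islands}(c), every cell of $W\setminus\HH_n$ is joined to $\partial W$ by a wet path in $W$. So all foreign points of these typings lie in $\HH_n$, and
\begin{equation}\label{factor}
Z(\Lambda;\text{sketch})\le q^{C\#\gamma/\ell}\,Z(U)\,e^{z|S|}\,Z^{\rm wet}(W).
\end{equation}
Apply Lemmas \ref{surface} and \ref{sea}, together with (\ref{vol}), (\ref{gain}), $c_0L\le z\le p$ and $\#\partial W\le C\#\gamma$. Since $Z(\Lambda)\ge e^{p|\Lambda|}$,
\begin{equation}\label{final}
\log P_\Lambda(\text{sketch})\le\bd-\big(c-C/\ell-C\delta-C\eta-C/L\big)L\#\gamma .
\end{equation}
Here $c$ and $C$ depend only on $d$. Choose the parameters so that the bracket exceeds $c/2$. Summing over sketches proves the lemma for large $q$.

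\subsubsection{When (H2) holds}

Only the use of the Surface Lemma must be changed, since it is now available at $z_1$ only. We have $p(z)-p(z_1)\ge z-z_1-C\eta L$, and convexity gives $p(z)-p(z_1)\ge(1-\eta)z_1\log(z/z_1)$. Use the first bound for $z\ge1.1z_1$ and the second otherwise. For small $\eta$ we obtain
\begin{equation}\label{slope}
p(z)-p(z_1)\ge\max\{0.9(z-z_1),\ z-z_1-C\eta L\}.
\end{equation}

Let $D'$ be the union of the grid cubes of side $s$ contained in $D$, if there are at least $\#\gamma$ of them. Otherwise put $D'=\emptyset$. A grid cube which meets $D$ without being contained in it meets $\gamma$. So $U\setminus D'$ meets at most $Cs^d\#\gamma$ cells, and $|D|\le2|D'|$ when $D'\neq\emptyset$.

Let $E=\{\#\w_{D'}\le z|D'|/2\}$. The long points of $D'$ lie in $\HH_n$, so
$$
\#\w_{D'}\le(0.41+4\eta)z|D'|+z\sum_{Q\subset D'}X_Q .
$$
If $E$ fails, then $\sum X_Q\ge m$, where $m\ge\#\gamma$ is the number of cubes of $D'$. By Lemma \ref{short} and successive conditioning, this has probability at most $(2e^{-\lambda})^m$. As $\lambda$ is arbitrary, these configurations can be discarded, even after summing over sketches. So $Z(U)$ may be replaced by $Z(U;E)$ in (\ref{factor}).

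We now lower the activity from $z$ to $z_1$. First lower it to $z'=\max(z_1,z/2)$ in $D'$. On $E$, this reduces the logarithm of the weight by at most
$$
\tfrac12z|D'|\log(z/z')\le0.7(z-z')|D'|.
$$
Then drop the constraint $E$ and lower the activity to $z_1$ everywhere. By (G2), lowering it from $u$ to $z_1$ in a cell $x$ reduces $\log Z$ by at most $(u-z_1)|U\cap x|+\log(u/z_1)$. Since $z-z'\ge(z-z_1)/2$, the total reduction due to $D'$ is at most $(0.85+C/L)(z-z_1)|D'|$. By (\ref{slope}) and the Surface Lemma at $z_1$,
\begin{align*}
\log Z(U;E)&\le\log Z_{z_1}(U)+(p(z)-p(z_1))|U|+C(1+\eta L)s^d\#\gamma\\
&\le p(z)|V|-cL|\partial_\alpha V|+C(1+\eta L)s^d\#\gamma .
\end{align*}
This adds the error $C(\eta+1/L)s^d$ to the bracket in (\ref{final}). It is harmless, because $\eta$ and $q$ are chosen after $s$. \qed

\subsection{Proof of the Surface Lemma}\label{Ssurf}

A porous halo loses free energy in proportion to its volume. For a thick halo, we fill the complement with an equilibrium sample and improve that sample along the cut. Finally we split a general halo into a porous part and a thick part.

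For a bounded Borel set $A$, put $\psi_A(h)=|A\setminus(A+h)|$. This function is even and subadditive.

\subsubsection{When the halo is porous}

\begin{lemma}\label{porous}
Given $\beta,R>0$, there is $c'>0$ such that the following holds for large $q$ and $z\in I$. If $U$ is compact with halo $V$, and $\psi_V(h_0)\ge\beta|V|$ for some $|h_0|\le R$, then $\log Z(U)\le(p-c'L)|V|$.
\end{lemma}

\begin{proof}
Put $\psi=\psi_V/|V|$. For an integer $m$, let $N=\{h\in B(0,2):\psi(h)<\beta/(2\,m!)\}$. The sets $N+jh_0/m!$, $0\le j\le m$, are disjoint. Otherwise $\psi(jh_0/m!)<\beta/m!$ for some $1\le j\le m$, and subadditivity would give $\psi(h_0)<\beta$. Hence $|N|\le|B(0,R+2)|/m$.

Fix $\eps=\eps(d)$ with $p\eps\le L/2$ on $I$. By the bound on $|N|$, there is $T=T(\beta,R)$ such that $\int_{B(0,2)}e^{-T\psi}\le\eps/2$. Use this $T$ in (\ref{leaves}). Given $x\in Y$, the point $x+h$ lies in $Y$ with probability $e^{-T\psi(h)}$. By Markov's inequality, the set
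$$
Y'=\{x\in Y:\ |Y\cap B(x,2)|\le\eps\}
$$
has volume fraction at least $e^{-T}/2$. So with probability at least $e^{-T}/4$, it fills a fraction at least $e^{-T}/4$ of a given cell.

Among such cells of $\Lambda$, select $M$ separated ones, with $EM\ge ce^{-T}|\Lambda|$. By (\ref{basic}), the part of $Y'$ in each has partition function at least $q$ when $q$ is large. Removing from $Y$ all points within distance $1$ of these cells removes volume at most $M\eps$. Lemma \ref{bulk} gives
$$
\log Z(Y\cap\Lambda)\ge p(|Y\cap\Lambda|-M\eps)+ML\ge p|Y\cap\Lambda|+ML/2 .
$$
The last term of (\ref{leaves}) is thus at least $e^{-T}(p+cL)$, and the lemma follows.
\end{proof}

It follows that finite clusters rarely lie next to a substantial piece of a large cluster.

\begin{lemma}\label{sponge}
For each $\eps>0$ there is $\ell_1$ such that the following holds for large $q$ and every WR process with $z\in I$. The roots which have, within distance $3$, more than $\eps z$ points from clusters of diameter greater than $\ell_1$, have intensity at most $\eps$.
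\end{lemma}

\begin{proof}
In this proof, long and short refer to $\ell_1$, and $\delta,s$ are auxiliary parameters. Let $Q$ be a cube of side $s$ much larger than $\ell_1$. Roots of long clusters have intensity at most $C/\ell_1$, and at most $C\ell_1s^{d-1}$ roots lie within distance $\ell_1+5$ of $\partial Q$. It suffices to show that, with probability tending to $1$, $Q$ contains at most $\eps|Q|/2$ other roots with the stated property. By (G2), we may assume that each pixel of $Q$ has at most $2z\delta^d$ points.

Let $U$ and $S$ be the unions of the pixels meeting short and long clusters of $\w_Q$, and let $V$ be the halo of $U$. Each root $y$ in question satisfies $B(y,\frac12)\subset V$. By Lemma \ref{overlap}, it also satisfies $|B(y,4)\setminus V|\ge\eps/2-C\delta\ge\eps/4$. If there are more than $\eps|Q|/2$ such roots, then $\int_{B(0,5)}\psi_V\ge c\eps^2|Q|$. Lemma \ref{porous} then gives $\log Z(U)\le p|V|-c_\eps L|Q|$, where $c_\eps$ does not depend on $\ell_1,\delta,s$.

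The configurations with these sets $U,S$ have weight at most $Z(U)e^{z|S|}q^{C|Q|/\ell_1}$. By Lemma \ref{overlap} and (\ref{cond}), their probability is at most
$$
\exp\{-(c_\eps-C\delta-C/\ell_1-C/s)L|Q|\}.
$$
Choose $\delta,\ell_1,s$ so that the bracket is positive. The number of pairs $(U,S)$ does not depend on $q$, so the total probability tends to $0$.
\end{proof}

\subsubsection{When the halo is thick}

\begin{lemma}\label{shore}
For each sufficiently small $\alpha>0$ there is $c'>0$ such that the following holds for large $q$ under (H1). Put $R=1/\alpha$. Let $A$ be a bounded Borel set, and let $y_1,\dots,y_m$ be points at mutual distances at least $4R$ with $|A\cap B(y_j,R)|=\alpha$. Then
$$
\log Z(A)\ge p|A|+c'Lm .
$$
\end{lemma}

\begin{proof}
Take a WR process with intensity at most $z/2$, and make it isotropic by a random rotation. By (\ref{kappa}), $\kappa L\ge z-\frac z2(1+\log2)$, so $\kappa\ge\kappa_0:=0.15c_0$. Call a root \emph{lean} if there are at most $\eps z$ points within distance $3$ of it. The number $\eps=\eps(\alpha)\le\kappa_0/2$ is chosen in Case 1.\\

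\textbf{Case 1:} lean roots have intensity at least $\kappa_0/2$.

Consider a half-ball $B^+=\{w\in B(x,1):e\cdot(w-x)\ge0\}$, where $|e|=1$. Let $t$ be small, and suppose that a lean root $y$ lies in $B(x+te,t^2)$. Any other root $w\in B^+$ has $|w-y|>1$, so
$$
(1-t^2)^2<|w-x-te|^2\le1+t^2-2t\,e\cdot(w-x).
$$
This forces $|e\cdot(w-y)|\le2t$. At most $C$ roots lie within distance $2$ of $y$. By isotropy, the mean number of them in this slab, for a typical lean root $y$, is at most $Ct$. Fix $t=t(d)$ with $Ct\le\frac12$. We conclude that, with probability at least $c_1:=\kappa_0|B(0,t^2)|/4$,
\begin{equation}\label{half}
B^+\text{ contains at most one root, and }\#\w_{B(x,2)}\le\eps z .
\end{equation}
The constant $c_1$ depends neither on $\alpha$ nor on $\eps$.

By a covering argument, there is $x_j\in B(y_j,R)$ such that $F_j=A\cap B(x_j,\alpha)$ has volume at least $c_2=c_2(\alpha)>0$. Put $G_j=A\cap B(x_j,1+\alpha)$. Take the half-ball $B^+$ at $x_j$ which points away from $y_j$. The opposite half-ball lies in $B(y_j,R)$, except for volume $C/R$. Hence $|G_j\setminus B^+|\le C\alpha$, and this set contains a root with probability at most $C\alpha$. Let $\mathcal J$ be the set of $j$ such that $G_j$ contains at most one root and at most $\eps z$ points. For small $\alpha$, (\ref{half}) gives $E\#\mathcal J\ge c_1m/2$.

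For $j\in\mathcal J$ it pays to empty $G_j$ and fill $F_j$ with a new cluster. To quantify this, for $J\subset\{1,\dots,m\}$ put $G_J=\bigcup_{j\in J}G_j$ and, for $\w\subset A$,
$$
f_J(\w)=q^{k(\w\setminus G_J)+\#J}\,\mathbf 1\{\#\w_{G_j}\le\eps z\text{ for all }j\in J\}.
$$
The configurations in $G_j$ with at most $\eps z$ points have $\nu$-mass at most $\eps^{-\eps z}e^{\eps z|G_j|}$. Choose $\eps$ so that this is at most $e^{c_2z/4}$. The sets $F_j$, $j\in J$, are separated from each other and from $A\setminus G_J$. So (\ref{basic}) gives, for large $q$,
$$
\int f_J\,d\nu\le Z(A\setminus G_J)\,(qe^{c_2z/4})^{\#J}\le Z(A)\,e^{-c_2z\#J/2}.
$$
Apply (\ref{var}) to $\w_A$ with $F=\sum_Jf_Je^{c_2z\#J/2}$. The exponent of $q$ in $f_{\mathcal J}(\w_A)$ is at least the number of roots in $A$. Therefore
$$
\log Z(A)+m\log2\ge\Ent(\w_A)+\kappa L|A|+c_1c_2zm/4 ,
$$
and Lemma \ref{bulk} concludes this case.\\

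\textbf{Case 2:} roots which are not lean have intensity at least $\kappa_0/2$.

In this case constants may depend on $\alpha$. Apply Lemma \ref{sponge} with $\eps/2$. The roots within distance $3$ of a cluster with diameter at most $\ell_1$ and at least $c\eps z$ points then have intensity at least $\kappa_0/4$. Such clusters thus have intensity at least $c\kappa_0\ell_1^{-d}$. By (G2), for a small constant $t'$, those contained in a ball of radius $t'$ have intensity tending to $0$. So the roots $y$ whose cluster contains a point $y+h$ with $t'\le|h|\le2$ have intensity $\kappa'\ge c$. Choosing this point uniformly makes the law of $h$ isotropic.

A cluster contributes to $k(\w_A)$ if $y\in A$, and also if $y\notin A$ and $y+h\in A$. Hence $Ek(\w_A)\ge\kappa|A|+\kappa'E\psi_A(h)$. By (\ref{var}) and Lemma \ref{bulk},
$$
\log Z(A)\ge p|A|+\kappa'L\,E\psi_A(h).
$$
Let $\bar\psi(u)$ be the mean of $\psi_A$ on the sphere of radius $u$. Since $\int_{B(0,2R)}\psi_A\ge m\alpha(|B(0,R)|-\alpha)$, there is $u\le2R$ with $\bar\psi(u)\ge cm$. As $d\ge2$, a vector of length $u$ is a sum of at most $2R/t'+2$ vectors of length $|h|$. Subadditivity, averaged over rotations, gives $\bar\psi(|h|)\ge cm$.
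\end{proof}

\subsubsection{The general case}

Fix $\alpha$ small enough for Lemma \ref{shore} and for the bounds in Lemma \ref{surface}, and put $R=1/\alpha$. Let $\Theta=\{y:|B(y,R)\setminus V|\le\alpha\}$. This set is compact and $\partial_\alpha V=V\setminus\Theta$. Any halo $V''\subset V\setminus\Theta$ satisfies $\int_{B(0,R)}\psi_{V''}\ge\alpha|V''|$, so Lemma \ref{porous} applies to it. This settles the case $\Theta=\emptyset$.

Otherwise, take a maximal family of $m\ge1$ points of the topological boundary of $\Theta$ at mutual distances at least $4R$. At these points $|B(y,R)\setminus V|=\alpha$. Let $u$ be the distance to $\Theta$, and put
$$
v_j=|V\cap\{3j<u\le3j+3\}|,\qquad t_j=m+\sum_{i\ge j}v_i .
$$
Then $\sum_{j\ge0}v_j=|\partial_\alpha V|$, and by maximality
\begin{equation}\label{growth}
v_0+\dots+v_j\le C(j+1)^dm .
\end{equation}

For $j\ge j_0:=\lceil R\rceil$, split $U$ into $U'=U\cap\{u\le3j+\frac32\}$ and $U''=U\cap\{u\ge3j+\frac32\}$. Their halos satisfy $|V'|+|V''|\le|V|+v_j$ and $|V''|\ge\sum_{i>j}v_i$. Lemma \ref{porous} gives $\log Z(U'')\le(p-cL)|V''|$.

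The halo $V'$ agrees with $V$ within distance $R$ of $\Theta$. Place $M$ copies of it in $\Lambda$ along a fixed, sufficiently sparse lattice, away from $\partial\Lambda$. Applying Lemma \ref{shore} to their complement gives
$$
\log Z(\Lambda)\ge M\log Z(U')+p(|\Lambda|-M|V'|)+cLMm .
$$
Letting $\Lambda$ grow, we get $\log Z(U')\le p|V'|-cLm$. By (\ref{basic}), for some $c_3=c_3(d)>0$,
$$
\log Z(U)\le p|V|+pv_j-c_3L\,t_{j+1}.
$$
Take the first $j\ge j_0$ with $pv_j\le c_3Lt_{j+1}/2$. For $j_0\le i<j$ we have $v_i\ge ct_{i+1}$, hence $t_i\ge(1+c)t_{i+1}$. If $j>j_0$, it follows that $v_{j_0}\ge c(1+c)^{j-j_0-1}m$. So (\ref{growth}) gives $j\le C$. Using (\ref{growth}) again, $t_{j+1}\ge c|\partial_\alpha V|$. This proves the Surface Lemma. \qed

\subsection{Proofs of geometrical lemmas}\label{Sgeo}

\begin{proof}[Proof of Lemma \ref{overlap}]
Let $X$ be the part of the first set lying within distance $3$ of the cell. In that cell, the points of $S\cap V$ are at distance between $1-\delta\sqrt d$ and $1+\delta\sqrt d$ from $X$. The Voronoi cells of $X$ are star-shaped about their centres, so $t^{-d}|X\oplus B(0,t)|$ is nonincreasing in $t$. The volume of this layer is therefore at most $C\delta$.
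\end{proof}

\begin{proof}[Proof of Lemma \ref{short}]
Here $\delta$ is an auxiliary pixel size. A \emph{family} is a finite collection of non-empty compact sets $K\subset Q$ at mutual distances at least $1-2\delta\sqrt d$. Its \emph{value} is $\Phi=\sum_K(L+z|K|)$. Dilating by $1+C\delta$ and thickening by $\delta$ makes the sets separated, and adds at least $|B(0,\delta)|$ to each volume. By (\ref{basic}) and Lemma \ref{bulk}, every family satisfies, for large $q$,
\begin{equation}\label{value}
\Phi\le\big(p+C(\delta+1/s)L\big)|Q| .
\end{equation}
Replacing each cluster of $\w_Q$ by the union of the pixels it meets produces a family. The configurations producing it have weight at most $e^\Phi$, and the number of such families does not depend on $q$.

Let $\eps$ be a small multiple of $\ell^{-d}$, and let $\delta$ and $1/s$ be small multiples of $\eps$. We claim that $\Phi\le(p-\eps L)|Q|$ whenever the sets coming from short clusters have total volume at least $0.4|Q|$. Suppose not. Call such a set $K$ \emph{big} if the sets of volume at most $|K|$ have total volume at least $0.36|Q|$. The big sets have total volume at least $0.04|Q|$, so there are at least $c\ell^{-d}|Q|$ of them.

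Repeat the family with period $s+1$ and translate it uniformly at random. Replace each big $K$ by its non-empty intersections with the translated sets. The result is again a family, and the pieces of $K$ have mean value
$$
(s+1)^{-d}\sum_{K'}\big(L|K-K'|+z|K||K'|\big).
$$
We always have $|K-K'|\ge|K|$. If $|K'|\le|K|$, the Brunn--Minkowski inequality gives
$$
|K-K'|\ge(|K|^{1/d}+|K'|^{1/d})^d\ge|K|+3|K'| .
$$
So the mean value is at least $(s+1)^{-d}(\Phi|K|+1.08L|Q|)$. As $p\ge z$ and $|K|\le C\ell^d$, this exceeds $z|K|+1.04L$. The total value rises on average by $c\ell^{-d}L|Q|$, contradicting (\ref{value}). This proves the claim.

By (\ref{cond}), the pixels of short clusters thus fill less than $0.4|Q|$, with conditional probability tending to $1$. By (G2), every pixel of $Q$ has at most $1.01z\delta^d$ points, also with conditional probability tending to $1$. When both hold, $Q$ is typical. Finally, (G2) bounds each exponential moment of $\#\w_Q/z$ uniformly, and the Cauchy--Schwarz inequality ends the proof.
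\end{proof}

\begin{proof}[Proof of Proposition \ref{asym}]
The wet process at $z_c$ gives $p(z_c)=z_c+o(L)$, since $\eta$ is arbitrary. Applying (\ref{value}) to the centres of a dense packing gives $p(z_c)\ge(\Delta_d/v-o(1))L$. This is the lower bound.

For the upper bound, suppose that $z:=L/v<z_c$; then $z\in I$. In a family, the sets $K\oplus B(0,\frac12-\delta\sqrt d)$ have disjoint interiors and volume at least $|K|+(1-C\delta)v$. So $\Phi\le(1+C\delta)z(s+1)^d$. Summing over pixel families and using $p|Q|\le\log Z(Q)$, we get $p(z)=z+o(L)$. On $[z,z_c)$ the pressure has slope at most $\frac12$, so $p(z)-z\ge(z_c-z)/2$. Hence $z_c\le z+o(L)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{islands}]
Distances are counted in steps. Recall that $b_{j+1}/b_j=g^{2j+1}$.

(a) and (b). A box of level $j$ lies within $4b_j$ of each cell of its island, and the island is more than $b_{j+1}/4$ from the rest of $\Gamma_j$. This gives (a). For (b), take as court the cube of radius $\lfloor b_{j+1}/10\rfloor$ around a cell of the island. The ratio of volumes is at most $Cg^{-d(2j+1)}$.

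(c) Take a path of $\sigma_{j+1}$-wet cells with endpoints outside the boxes of level $j$. It enters and leaves each box through its shell, which is then $\sigma_j$-wet. Rerouting along the shells gives a $\sigma_j$-wet path, and we descend to $j=0$. For the second assertion, suppose that the path has no $\sigma_j$-dry cell, with $j<n$. If it meets a box of level $j$, it also meets the shell, because of its diameter. That box is therefore labelled wet, so the path has no $\sigma_{j+1}$-dry cell.

(d) If $x\in\Gamma_n$ and $j<n$, every $y\in\Gamma_j$ within $b_{j+1}/4$ of $x$ belongs to $\Gamma_n$, since an island removing $y$ would be too close to $x$. The cells of $\Gamma_j$ within $2b_j$ of $x$ do not form an island. Applying the previous remark twice, we find $y\in\Gamma_n$ whose distance from $x$ lies in $(2b_j,\,2b_j+b_{j+1}/4]$. The cubes of radius $b_j$ around $x$ and $y$ are disjoint and lie within $b_{j+1}$ of $x$. By induction, each cell of $\Gamma_n$ has at least $2^j$ cells of $\Gamma_n$ within $b_j$ of it, for every $j\le n$.

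Tile space by nested grids of blocks of side $b_j$. A possible value $\gamma$ with $u$ cells meets at most $u_j=3^d2^{-j}u$ blocks of level $j$. Given the blocks it meets at level $j+1$, those of level $j$ can be chosen in at most $(eg^{d(2j+1)})^{u_j}$ ways. Given the blocks of level $n$, there are thus at most $e^{C_gu}$ choices for $\gamma$. If there are $m$ blocks of level $n$, then $u\ge3^{-d}2^nm$. With $\tau_0=C_g+3^d$, the sum is at most $2\sum_m\binom Mm e^{-2^nm}\le2\exp(Me^{-2^n})$.
\end{proof}

\end{document}
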